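\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[bookmarks=false]{hyperref}
\usepackage[shortlabels]{enumitem}

\numberwithin{equation}{section}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{letterquestion}[letterthm]{Question}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definition*}{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
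\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cq}{\mathfrak{q}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Ob}{\operatorname{Ob}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}

\title[Outer automorphism groups and their 3-cohomology obstructions]{Outer automorphism groups, modular flows \\ and their 3-cohomology obstructions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}\noindent
We prove that for every second countable locally compact group $G$, every class in $H^3(G,\T)$ is the obstruction of a $G$-kernel on the hyperfinite $\II_1$ factor. We then determine all the triples $(\Out(M),\sigma^M,\Ob(M))$, where $M$ is a full factor with locally compact outer automorphism group, $\sigma^M$ is its outer modular flow and $\Ob(M)$ is its obstruction class. A triple $(G,\iota,\theta)$ occurs if and only if $\iota$ is central and $\theta$ satisfies an explicit isotropy condition along $\iota$. For compact groups, this condition reduces to the quadratic relation found by Marrakchi. In particular, there is a full type $\III_1$ factor with outer automorphism group $\T^2$ and with no almost periodic state.
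\end{abstract}

\maketitle

\section*{Introduction and statement of the main results}

The outer automorphism group of a factor\footnote{Von Neumann algebras have separable predual, and locally compact groups are second countable.} $M$ carries two canonical structures. The first is Connes' outer modular flow $\sigma^M:\R\to\Out(M)$, whose range is central \cite{Co73}. The second is cohomological. A \emph{kernel} of a locally compact group $G$ on $M$ is a morphism $\kappa:G\to\Out(M)$ with a Borel lift to $\Aut(M)$. It has an obstruction $\Ob(\kappa)\in H^3(G,\T)$, which for infinite $M$ vanishes exactly when $\kappa$ lifts to an action \cite{Su80}. When $M$ is full, $\Out(M)$ is a Polish group \cite{Co74}. If this group is locally compact, its identity map is a kernel, and we write $\Ob(M)$ for the obstruction of this kernel.

Marrakchi \cite{Ma25} discovered that the two structures constrain each other. For a compact connected abelian group $K$, he identifies $H^3(K,\T)$ with the group of integral quadratic forms on the Lie algebra of $K$, and he realizes every class on the hyperfinite $\II_1$ factor $R$. Given a dense one-parameter subgroup $\iota:\R\to K$ with generator $\xi$, he shows that a form $\cq$ is the obstruction of a kernel satisfying $\kappa\circ\iota=\sigma^M$ if and only if $\cq(\xi)=0$ \cite[Theorem E]{Ma25}. This yields his main theorem, which produces full factors with almost periodic outer modular flow and no almost periodic state from quadratic relations between real numbers. These results are special cases of the following problem.

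\begin{letterquestion}\label{question}
Let $G$ be a locally compact group, $\iota:\R\to G$ a central one-parameter subgroup and $\theta\in H^3(G,\T)$. When is there a kernel $\kappa:G\to\Out(M)$ with $\kappa\circ\iota=\sigma^M$ and $\Ob(\kappa)=\theta$? When is $(G,\iota,\theta)$ the whole triple $(\Out(M),\sigma^M,\Ob(M))$ of a full factor?
\end{letterquestion}

So far, the obstruction and the group $\Out(M)$ have been prescribed separately. For discrete groups, Jones realized every class on $R$ \cite{Jo79}. Bischoff and Karmakar used conformal nets to treat tori \cite{BK24} and compact simple Lie groups \cite{BK26} on the amenable $\III_1$ factor, and Nishihara treated compact groups on full factors \cite{Ni26}. In the other direction, Vaes showed that every locally compact group is the outer automorphism group of a full $\II_1$ factor \cite{Va24}. Novac and Vaes then realized every pair $(G,\iota)$ with $\iota$ injective as $(\Out(M),\sigma^M)$ for a full $\III_1$ factor \cite{NV26}. In their construction $G$ lifts to $\Aut(M)$, so that $\Ob(M)=0$.

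We answer Question \ref{question} completely. The first step is to extend Jones' theorem to all locally compact groups.

\begin{letterthm}\label{main hyperfinite}
For every locally compact group $G$ and every $\theta\in H^3(G,\T)$, there is an injective kernel $\kappa:G\to\Out(R)$ on the hyperfinite $\II_1$ factor with $\Ob(\kappa)=\theta$.
\end{letterthm}

To bring in the modular flow we need a definition. For a Borel cocycle $\omega\in Z^3(G,\T)$, for $g,h\in G$ and for central elements $y,z\in G$, put
$$\omega^g(y,z)=\frac{\omega(g,y,z)\,\omega(y,z,g)}{\omega(y,g,z)},\qquad \omega_z(g,h)=\frac{\omega(z,g,h)\,\omega(g,h,z)}{\omega(g,z,h)}.$$

\begin{definition*}
Write $z_t=\iota(t)$. The class $[\omega]$ is \emph{isotropic along $\iota$} if there is a Borel map $\lambda:G\times\R\to\T$ such that, for all $g,h\in G$ and $s,t\in\R$,
\begin{enumerate}[(I1)]
\item $\lambda(g,s)\lambda(g,t)=\omega^g(z_s,z_t)\,\lambda(g,s+t)$,
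\item $\lambda(gh,t)=\omega_{z_t}(g,h)\,\lambda(g,t)\lambda(h,t)$,
\item $\lambda(z_t,t)=1$.
\end{enumerate}
\end{definition*}

This depends only on the class: if $\omega$ is multiplied by $\partial b$, multiply $\lambda(g,t)$ by $b(z_t,g)/b(g,z_t)$. The zero class is always isotropic, and every class is isotropic along the trivial subgroup. The pair $(\omega,\lambda)$ is a continuous relative of the modular obstruction of Katayama and Takesaki \cite{KT03}. Here is our main result.

\begin{letterthm}\label{main classification}
Let $G$ be a locally compact group, $\iota:\R\to G$ a continuous morphism with central range and $\theta\in H^3(G,\T)$. The following are equivalent:
\begin{enumerate}
\item The class $\theta$ is isotropic along $\iota$.
\item There is a kernel $\kappa:G\to\Out(M)$ on some factor $M$ with $\kappa\circ\iota=\sigma^M$ and $\Ob(\kappa)=\theta$.
\item There is such a kernel with $M$ amenable and $\kappa$ injective.
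\item There is such a kernel with $M$ full and $\kappa:G\to\Out(M)$ an isomorphism of topological groups.
\end{enumerate}
If $\iota$ is trivial, the factors in $(3)$ and $(4)$ can be taken of type $\II_1$. If $\iota$ is injective, they can be taken of type $\III_1$, and the conditions also hold if and only if $\theta$ is the obstruction of a kernel $\kappa:G\to\Out(R)$ with $\kappa\circ\iota$ trivial.
\end{letterthm}

The case $\theta=0$ gives back the realization theorems of \cite{Va24,NV26} for locally compact groups. We do not address factors whose outer automorphism group is not locally compact. When $\iota$ is trivial, there is no constraint at all.

\begin{lettercor}
For every locally compact group $G$ and every $\theta\in H^3(G,\T)$, there is a full $\II_1$ factor $M$ with $(\Out(M),\Ob(M))\cong(G,\theta)$.
\end{lettercor}

For compact groups, Marrakchi's quadratic relation turns out to be the only constraint, and his main theorem \cite[Theorem B]{Ma25} can be sharpened. A subgroup of $\R$ is called \emph{quadratically free} if the multiplication map is injective on its symmetric square.

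\begin{lettercor}\label{main compact}
\begin{enumerate}
\item Suppose that $G$ is compact. Let $K=\overline{\iota(\R)}$, let $\xi$ be the generator of $\iota$, and let $\cq$ be the quadratic form of $\theta|_K$. Then $(G,\iota,\theta)$ is the triple of a full factor if and only if $\cq(\xi)=0$.
\item Let $S<\R^*_+$ be a countable subgroup and $\iota_S:\R\to\widehat S$ the dual morphism. There is a full factor $M$ with $(\Out(M),\sigma^M)\cong(\widehat S,\iota_S)$ and with no almost periodic state if and only if $\log(S)$ is not quadratically free.
\end{enumerate}
\end{lettercor}

For $S=\langle 2,2^{\sqrt2}\rangle$, we obtain a full $\III_1$ factor with $\Out(M)=\T^2$ and no almost periodic state. Noncompact groups show a further constraint (Remark \ref{remark R3}).

Let us describe the proofs. For Theorem \ref{main hyperfinite}, we show that every $\T$-valued cohomology class dies in some probability measure preserving action. This is a version of Jones' idea of killing $\theta$ by an abelian extension, carried out along a cross section. It realizes $\theta$ on an abelian algebra, and we remove the center by an inductive limit. The modular flow is then inserted with the crossed product by $\R$ used in \cite[Section 5]{Ma25}. The main work is to pass from (3) to (4). We encode a kernel on an amenable factor $B$ in a $B$-bimodule, and we let a property (T) group $\Gamma$ of Chifan, Ioana, Osin and Sun act on the operator-valued free Araki--Woods algebra of an induced bimodule. Popa's deformation/rigidity theory \cite{Po06,IPP08} shows that every automorphism of the crossed product fixes $\rL(\Gamma)$ up to unitary conjugacy. The action is chosen so that the only such automorphisms come from $G$.

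Section 1 contains preliminaries. Theorem \ref{main hyperfinite} is proved in Section 2. Section 3 deals with the isotropy condition, and Section 4 with full factors. The remaining statements are deduced in Section 5.

\tableofcontents

\section{Preliminaries on kernels and crossed products}

\subsection{Kernels}
Cochains are Borel maps and cocycle identities hold everywhere. This gives the same cohomology as the almost everywhere version \cite[Theorem 5]{Mo76}. We will use that $H^n(\R,\T)=0$ for $n\geq2$, and that $H^n(G,\R)=0$ for compact $G$ and $n\geq1$ (see \cite{AM13}). We write $\epsilon_M:\Aut(M)\to\Out(M)$ for the quotient map. All weights are faithful, normal and semifinite.

Let $\omega\in Z^3(G,\T)$. An \emph{$\omega$-action} on a von Neumann algebra $M$ is a pair of Borel maps $\alpha:G\to\Aut(M)$ and $u:G^2\to\cU(M)$ such that
\begin{equation}\label{omega action}
\begin{aligned}
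\alpha_g\alpha_h&=\Ad(u(g,h))\,\alpha_{gh},\\
\alpha_g(u(h,k))\,u(g,hk)&=\omega(g,h,k)\,u(g,h)\,u(gh,k).
\end{aligned}
\end{equation}
On a factor, the kernels with obstruction $[\omega]$ are exactly the maps $\epsilon_M\circ\alpha$ coming from $\omega$-actions. For a Borel map $w:G\to\cU(M)$, the \emph{perturbation} of $(\alpha,u)$ by $w$ is the $\omega$-action given by $\Ad(w_g)\alpha_g$ and $w_g\alpha_g(w_h)u(g,h)w_{gh}^*$.

When $\omega=1$ we speak of a \emph{cocycle action}. It has a crossed product $M\rtimes G$, generated by $M$ and by unitaries $V_g$ which implement $\alpha_g$ and satisfy $V_gV_h=u(g,h)V_{gh}$. A perturbation does not change the inclusion $M\subset M\rtimes G$. After tensoring with $\cB(\ell^2)$, every cocycle action can be perturbed into an action \cite[Theorem 4.1.3]{Su80}.

\begin{remark}\label{corner}
Let $N$ be a $\II_1$ factor. Then $\Out(N)$ is the group of trace preserving classes in $\Out(N\ovt\cB(\ell^2))$. A trace preserving $\omega$-action on $N\ovt\cB(\ell^2)$ can be perturbed so as to fix $\cB(\ell^2)$ pointwise, and it then comes from an $\omega$-action on $N$.
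\end{remark}

\begin{lemma}\label{bijective}
If a kernel $\kappa:G\to\Out(M)$ on a factor is bijective, then $M$ is full and $\kappa$ is a homeomorphism.
\end{lemma}
\begin{proof}
Let $\alpha$ be a Borel lift. The map $(w,g)\mapsto\Ad(w)\alpha_g$ is a Borel bijection from $\cU(M)/\T\times G$ onto $\Aut(M)$, so its inverse is Borel. Hence $\kappa^{-1}\circ\epsilon_M:\Aut(M)\to G$ is a surjective Borel morphism of Polish groups. It is therefore continuous and open, and its kernel $\Inn(M)$ is closed.
\end{proof}

\subsection{Infinite tensor products}
Let $\iota:\R\to G$ be a central one-parameter subgroup. Let $G$ act on the CAR algebra of $\rL^2(G)\otimes\ell^2$ by the Bogoljubov automorphisms of the regular representation. The flow obtained by composing with $\iota$ has a unique KMS state $\psi_0$ at the modular temperature, namely a quasi-free state \cite[Sections 5.2 and 5.3]{BR97}. By uniqueness, $\psi_0$ is a $G$-invariant factor state. In the GNS representation we get an amenable factor $A_0$ with a faithful normal state $\psi_0$ and a faithful $\psi_0$-preserving action $\beta^0$ of $G$, such that $\beta^0_{\iota(t)}=\sigma^{\psi_0}_t$. We call the infinite tensor power
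$$(A,\psi,\beta)=(A_0,\psi_0,\beta^0)^{\otimes\N}$$
the \emph{model action} of $(G,\iota)$. It satisfies $\beta_{\iota(t)}=\sigma_t^\psi$. If $\iota$ is trivial, then $A\cong R$ and $\psi$ is the trace.

The first assertion of the next lemma goes back to Vaes \cite{Va05}.

\begin{lemma}\label{outer}
Let $(A,\psi,\beta)$ be the infinite tensor power of a faithful action $\beta^0$ of $G$ on a factor $A_0$ which preserves a faithful normal state $\psi_0$. Let $(\gamma,u)$ be a cocycle action of $G$ on a factor $N$. Put $C=N\ovt A$ and $\cC=C\rtimes_{\gamma\otimes\beta}G$. Then $C'\cap\cC=\C$, and every unitary of $\cC$ which normalizes $C$ lies in $\cU(C)V_g$ for a unique $g\in G$. In particular, $\beta_g$ is outer for $g\neq1$.
\end{lemma}
\begin{proof}
After tensoring $N$ with $\cB(\ell^2)$ and perturbing, we may assume that $\gamma$ is an action. Let $\varrho$ be the right regular representation. Then $\cC$ is the fixed point algebra of $\gamma\otimes\beta\otimes\Ad\varrho$ in $C\ovt\cB(\rL^2(G))$. The copy of $C$ consists of the functions $\pi(c):g\mapsto(\gamma\otimes\beta)_g^{-1}(c)$, and $\pi(C)=\cC\cap(C\ovt\rL^\infty(G))$.

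Let $X\in C\ovt\cB(\rL^2(G))$ commute with $\pi(C)$. Take $a\in A_0$ and $b\in A_0'\subset\cB(\rL^2(A_0))$, and let $a_n,b_n$ be their copies in the $n$th tensor factor. Then $X$ commutes with $b_n\pi(a_n)$, which converges weakly to the scalar function
$$g\mapsto\langle b\,\beta^0_{g^{-1}}(a)\psi_0^{1/2},\psi_0^{1/2}\rangle.$$
These continuous functions separate the points of $G$, so $X$ commutes with $\rL^\infty(G)$. Thus $X$ is a function from $G$ to $C$, with central values almost everywhere. This shows that the relative commutant of $\pi(C)$ in $C\ovt\cB(\rL^2(G))$ is $\rL^\infty(G)$. In particular $\pi(C)'\cap\cC=\C$.

A unitary $W\in\cC$ which normalizes $\pi(C)$ also normalizes $\rL^\infty(G)$. The automorphism it induces there commutes with right translations, so it is the left translation by a unique $g$. Then $WV_g^*$ commutes with $\rL^\infty(G)$, and therefore lies in $\pi(C)$. The last assertion follows by taking $N=\C$.
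\end{proof}

\section{Kernels on the hyperfinite $\II_1$ factor}

A \emph{pmp $G$-space} is a standard Borel space $X$ with a Borel action of $G$ and an invariant probability measure. An \emph{$n$-cochain on $X$} is a Borel map $c:X\times G^{n+1}\to\T$ which is invariant under the diagonal left action of $G$. The coboundary $\partial$ is the alternating product in the $G$-variables. The formula
$$c(g_1,\dots,g_n)=c(\,\cdot\,;1,g_1,g_1g_2,\dots,g_1\cdots g_n)$$
turns $c$ into an inhomogeneous cochain with values in $\cU(\rL^\infty(X))$, compatibly with $\partial$. The cochains on a point are the usual cochains of $G$.

\begin{lemma}\label{efface}
Let $c$ be an $n$-cocycle on a pmp $G$-space $X$, with $n\geq2$. There are a pmp $G$-space $Y$, an equivariant measure preserving map $\pi:Y\to X$ and an $(n-1)$-cochain $b$ on $Y$ such that $\partial b=\pi^*c$.
\end{lemma}
\begin{proof}
Take a free pmp $G$-space $Z$ \cite[Proposition 1.2]{AEG94}, and a Borel set $Z_0\subset Z$ which meets every orbit in a nonempty countable set \cite{Ke92}. The sets $\Xi(z)=\{g\in G\mid g^{-1}z\in Z_0\}$ are nonempty and countable, and $\Xi(gz)=g\,\Xi(z)$. By the Lusin--Novikov theorem they can be enumerated in a Borel way. Let $f(z)\in\Xi(z)$ be a Borel choice, and put
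$$\nu_z:G\to\Xi(z),\qquad \nu_z(g)=g f(g^{-1}z).$$
Then $\nu_{hz}(hg)=h\nu_z(g)$.

For $(x,z)\in X\times Z$, let $Y_{x,z}$ be the set of maps $a:\Xi(z)^n\to\T$ such that $\partial a=c(x;\cdot)$ on $\Xi(z)^{n+1}$. It contains $c(x;f(z),\cdot)$. So it is a coset of the compact group $\{a\mid\partial a=1\}$, and it carries a unique translation invariant probability measure. Let $Y$ be the set of triples $(x,z,a)$ with $a\in Y_{x,z}$. Through the Borel enumeration of $\Xi(z)$, it is a standard probability space fibered over $X\times Z$. The group $G$ acts by $g(x,z,a)=(gx,gz,a\circ g^{-1})$. This action is Borel and affine between the fibers, so it preserves the measure.

Define two $(n-1)$-cochains on $Y$ by
\begin{align*}
b'(x,z,a;g_1,\dots,g_n)&=a(\nu_z g_1,\dots,\nu_z g_n),\\
b''(x,z,a;g_1,\dots,g_n)&=\prod_{i=1}^{n}c(x;g_1,\dots,g_i,\nu_zg_i,\dots,\nu_zg_n)^{(-1)^{i-1}}.
\end{align*}
Let $\nu^*c$ be obtained from $\pi^*c$ by applying $\nu_z$ to all the $G$-variables. Then $\partial b'=\nu^*c$. The cochain $b''$ is the usual prism homotopy applied to the cocycle $c$, so $\partial b''=\nu^*c/\pi^*c$. We take $b=b'/b''$.
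\end{proof}

\begin{theorem}\label{action on R}
For every $\omega\in Z^3(G,\T)$, there is an $\omega$-action on $R$.
\end{theorem}
\begin{proof}
We construct pmp $G$-spaces $X_n$ and $2$-cochains $b_n$ on $X_n$ with $\partial b_n=\omega$. Lemma \ref{efface} gives $(X_0,b_0)$. Given $(X_n,b_n)$, the quotient of the two pullbacks of $b_n$ to $X_n\times X_n$ is a $2$-cocycle. By Lemma \ref{efface}, we get an equivariant measure preserving map $(\pi_1,\pi_2):X_{n+1}\to X_n\times X_n$ and a $1$-cochain $a_n$ on $X_{n+1}$ with
$$\partial a_n=\pi_2^*b_n/\pi_1^*b_n.$$
We put $b_{n+1}=\pi_1^*b_n$.

Let $N_n=\rL^\infty(X_n)\otimes M_2(\C)^{\otimes n}$, with its natural trace $\tau$ and with the action $\sigma$ of $G$ coming from $X_n$. In inhomogeneous notation, $(\sigma,b_n)$ is an $\omega$-action on $N_n$. Consider the equivariant trace preserving embeddings
$$j_n:N_n\to N_{n+1},\qquad j_n(x)=\diag(x\circ\pi_1,x\circ\pi_2).$$
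The unitaries $d_n(g)=\diag(1,a_n(g))\in N_{n+1}$ commute with $j_n(N_n)$, and
\begin{equation}\label{gluing}
d_n(g)\,\sigma_g(d_n(h))\,b_{n+1}(g,h)\,d_n(gh)^*=j_n(b_n(g,h)).
\end{equation}
Define $w_0=1$ and $w_{n+1}(g)=j_n(w_n(g))d_n(g)$. Let $(\alpha^n,u_n)$ be the perturbation of $(\sigma,b_n)$ by $w_n$. Then $\alpha_g^{n+1}\circ j_n=j_n\circ\alpha_g^n$, and \eqref{gluing} gives $u_{n+1}=j_n\circ u_n$. We thus obtain a trace preserving $\omega$-action on the tracial inductive limit $N$ of the algebras $N_n$.

The algebra $N$ is hyperfinite and infinite dimensional. It remains to check that it is a factor. Let $T_m:N_m\to\rL^\infty(X_m)$ be the center valued trace, and take $x\in N_n$ with $\tau(x)=0$. For $m\geq n$ we have
$$T_{m+1}(x)=\tfrac12\bigl(T_m(x)\circ\pi_1+T_m(x)\circ\pi_2\bigr).$$
Since $\pi_1$ and $\pi_2$ are independent, $\|T_{m+1}(x)\|_2^2=\frac12\|T_m(x)\|_2^2$. If $c$ is central in $N$, its expectation onto $N_m$ is central in $N_m$. Hence $|\tau(cx)|\leq\|c\|_2\|T_m(x)\|_2\to0$, and $c$ is a scalar.
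\end{proof}

\begin{proof}[Proof of Theorem \ref{main hyperfinite}]
Tensor the $\omega$-action of Theorem \ref{action on R} with the model action of $G$ for the trivial one-parameter subgroup. A tensor product of automorphisms of factors is inner only if both automorphisms are inner. So the resulting kernel is injective by Lemma \ref{outer}.
\end{proof}

\section{Kernels that contain the outer modular flow}\label{section modular}

We fix $G$, $\iota$ and $\omega$, and we write $z_t=\iota(t)$. For an $\omega$-action $(\alpha,u)$, put
$$e(g,t)=u(g,z_t)\,u(z_t,g)^*.$$
Then $e(z_t,t)=1$, and
\begin{align}
\alpha_g\alpha_{z_t}\alpha_g^{-1}&=\Ad(e(g,t))\,\alpha_{z_t},\label{e0}\\
\alpha_g(u(z_s,z_t))\,e(g,s+t)&=\omega^g(z_s,z_t)\,e(g,s)\,\alpha_{z_s}(e(g,t))\,u(z_s,z_t),\label{e1}\\
\alpha_g(e(h,t))\,e(g,t)\,\alpha_{z_t}(u(g,h))&=\omega_{z_t}(g,h)\,u(g,h)\,e(gh,t).\label{e2}
\end{align}
The first identity is clear. Each of the other two contains three terms of the form $\alpha_\bullet(u(\cdot,\cdot))$, and it follows by expanding them with \eqref{omega action}.

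We will use these identities as follows. Let $(v_t)_{t\in\R}$ be unitaries in a larger algebra, such that $\Ad(v_t)$ extends $\alpha_{z_t}$ and $v_sv_t=\mu(s,t)u(z_s,z_t)v_{s+t}$ for some scalars $\mu(s,t)$. Given scalars $\lambda(g,t)$, put $v_t^g=\lambda(g,t)e(g,t)v_t$. By \eqref{e1},
\begin{equation}\label{v1}
v^g_sv^g_t=\frac{\lambda(g,s)\lambda(g,t)}{\omega^g(z_s,z_t)\lambda(g,s+t)}\;\mu(s,t)\,\alpha_g(u(z_s,z_t))\,v^g_{s+t}.
\end{equation}
If every $\alpha_g$ has an extension $\tilde\alpha_g$ with $\tilde\alpha_g(v_t)=v_t^g$, then \eqref{e2} gives
\begin{equation}\label{v2}
\tilde\alpha_g\tilde\alpha_h(v_t)=\frac{\omega_{z_t}(g,h)\lambda(g,t)\lambda(h,t)}{\lambda(gh,t)}\;u(g,h)\,\tilde\alpha_{gh}(v_t)\,u(g,h)^*.
\end{equation}

\begin{proposition}\label{necessity}
If $(\alpha,u)$ is an $\omega$-action on a factor $M$ and $\epsilon_M\circ\alpha\circ\iota=\sigma^M$, then $[\omega]$ is isotropic along $\iota$.
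\end{proposition}
\begin{proof}
Fix a weight $\varphi$ and write $\alpha_{z_t}=\Ad(w_t)\sigma_t^\varphi$, with $t\mapsto w_t$ Borel. The automorphisms of $M$ extend canonically to the core $M\rtimes_{\sigma^\varphi}\R$, and their extensions commute with the dual action \cite[Section XII.6]{Ta03}. The extensions $\tilde\alpha_g$ form an $\omega$-action with the same $u$, and $\tilde\alpha_{z_t}=\Ad(v_t)$ where $v_t=w_t\varphi^{\ri t}$.

The unitaries $v_sv_tv_{s+t}^*$ and $\tilde\alpha_g(v_t)v_t^*$ are fixed by the dual action, so they lie in $M$. They implement the same automorphisms of $M$ as $u(z_s,z_t)$ and $e(g,t)$ respectively. As $M$ is a factor, we get Borel scalar functions $\mu$ and $\lambda$ as above, with $\tilde\alpha_g(v_t)=v_t^g$. Since $\tilde\alpha_g$ is multiplicative, \eqref{v1} gives (I1). Since $(\tilde\alpha,u)$ is an $\omega$-action, \eqref{v2} gives (I2). Finally, $\tilde\alpha_{z_t}(v_t)=v_t$ gives (I3).
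\end{proof}

For the converse, we adapt the crossed product of \cite[Section 5]{Ma25}.

\begin{proposition}\label{sufficiency}
If $[\omega]$ is isotropic along $\iota$, there are an amenable factor $B_0$, a weight $\varphi_0$ on $B_0$ and a $\varphi_0$-preserving $\omega$-action $\tilde\alpha$ on $B_0$ such that $\epsilon_{B_0}\circ\tilde\alpha\circ\iota=\sigma^{B_0}$.
\end{proposition}
\begin{proof}
Take an $\omega$-action $(\alpha,u)$ on $R$. Let $(A_1,\psi_1)$ be the algebra and the state of the model action of $(\R,\id)$. Since $H^3(\R,\T)=0$, there is a Borel map $\mu:\R^2\to\T$ such that $\gamma_t=\alpha_{z_t}\otimes\sigma^{\psi_1}_{-t}$ and $\mu(s,t)u(z_s,z_t)$ form a cocycle action of $\R$ on $R\ovt A_1$. Let $B_0$ be its crossed product, with canonical unitaries $v_t$ and dual action $\hat\gamma_p(v_t)=e^{\ri pt}v_t$. It is amenable. By Lemma \ref{outer}, $(R\ovt A_1)'\cap B_0=\C$, so $B_0$ is a factor.

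Let $\varphi_0$ be the dual weight of $\tau\otimes\psi_1$. It is invariant under every automorphism which commutes with $\hat\gamma$ and preserves $\tau\otimes\psi_1$. This applies to $\Ad(v_t)$. So $\sigma^{\varphi_0}$ fixes $v_t$, and it restricts to $\id\otimes\sigma^{\psi_1}$ on $R\ovt A_1$.

Let $\lambda$ satisfy (I1)--(I3). By \eqref{e0}, \eqref{v1} and (I1), the automorphism $\alpha_g\otimes\id$ conjugates our cocycle action onto its perturbation by $t\mapsto\lambda(g,t)e(g,t)$. Hence it extends to an automorphism $\tilde\alpha_g$ of $B_0$ with $\tilde\alpha_g(v_t)=v_t^g$. This extension is Borel in $g$, commutes with $\hat\gamma$ and preserves $\varphi_0$. By \eqref{v2} and (I2), $(\tilde\alpha,u)$ is an $\omega$-action.

The automorphisms $\tilde\alpha_{z_s}$ and $\Ad(v_s)\sigma_s^{\varphi_0}$ agree on $R\ovt A_1$. By irreducibility, their images of $v_t$ differ by a scalar, and this scalar is a Borel character of $t$. Thus
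$$\tilde\alpha_{z_s}=\Ad(v_s)\,\sigma_s^{\varphi_0}\,\hat\gamma_{f(s)}$$
for a Borel function $f:\R\to\R$. The three factors on the right commute for all values of the parameters. Comparing $\tilde\alpha_{z_r}\tilde\alpha_{z_s}$ with $\Ad(u(z_r,z_s))\tilde\alpha_{z_{r+s}}$, we see that $f$ is additive, say $f(s)=cs$. By (I3), $\tilde\alpha_{z_t}$ fixes $v_t$. So $e^{\ri ct^2}=1$ for all $t$, and $c=0$.
\end{proof}

\section{Full factors with prescribed outer automorphism group}\label{section full}

Assume that $[\omega]$ is isotropic along $\iota$. Take $(B_0,\varphi_0)$ from Proposition \ref{sufficiency}. If $\iota$ is trivial, take instead $(B_0,\varphi_0)=(R,\tau)$ with the $\omega$-action of Theorem \ref{action on R}. Let $(A,\psi,\beta)$ be the model action of $(G,\iota)$, and put
\begin{equation}\label{def B}
(B,\varphi)=(B_0,\varphi_0)\ovt(\cB(\ell^2),\Tr)\ovt(A,\psi).
\end{equation}
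Then $B$ is an infinite amenable factor. The tensor product $\omega$-action $(\alpha,u)$ on $B$ preserves $\varphi$. The kernel $\epsilon_B\circ\alpha$ is injective by Lemma \ref{outer}, and $\epsilon_B\circ\alpha\circ\iota=\sigma^B$. In this section we prove the following theorem.

\begin{theorem}\label{rigid}
There are an infinite factor $M$, a weight $\phi_M$ on $M$ and a $\phi_M$-preserving $\omega$-action $\hat\alpha$ on $M$ such that $\kappa=\epsilon_M\circ\hat\alpha$ is bijective and $\kappa\circ\iota=\sigma^M$. If $\iota$ is trivial, $M$ is of type $\II_\infty$ and $\phi_M$ is its trace.
\end{theorem}

\subsection{A rigid group}
The following result provides the rigidity.

\begin{theorem}[Chifan--Ioana--Osin--Sun]\label{CIOS}
There is an extension $1\to\bigoplus_{i\in I}\Sigma_i\to\Gamma\to\overline\Gamma\to1$ with the following properties.
\begin{enumerate}
\item $\overline\Gamma$ is a nontrivial ICC subgroup of a hyperbolic group.
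\item The $\Sigma_i$ are copies of a nontrivial abelian group. They are permuted by conjugation according to an action $\overline\Gamma\curvearrowright I$ with amenable stabilizers.
\item $\Gamma$ has property (T), and $P=\rL(\Gamma)$ is a $\II_1$ factor with trivial outer automorphism group and trivial fundamental group.
\end{enumerate}
\end{theorem}

Indeed, there is a perfect property (T) group $\Gamma$ with trivial $\Out(\Gamma)$ which satisfies (1) and (2), by \cite[Theorem 2.10]{CIOS24} (see also \cite[Section 3]{CDD22}). Item (3) then follows from \cite[Theorem 1.3]{CIOS23}. We write $u_\gamma$ for the canonical unitaries of $P$.

\begin{lemma}\label{subgroup}
There is a subgroup $\Lambda<\Gamma$ of infinite index, with a surjection $\Lambda\to\F_5$ onto a free group of rank $5$, such that the following holds. The preimage $\Lambda_0$ of any nontrivial normal subgroup of $\F_5$ acts with infinite orbits on $(\Gamma/\Lambda)\setminus\{\Lambda\}$, and also on $\Gamma\setminus\{1\}$ by conjugation.
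\end{lemma}
\begin{proof}
The group $\overline\Gamma$ is acylindrically hyperbolic and has no nontrivial finite normal subgroup. By \cite[Theorem 6.14 and Proposition 4.33]{DGO17}, it has a malnormal subgroup $F\cong\F_5$. This subgroup is proper because of property (T). Let $\Lambda$ be the preimage of $F$.

A nontrivial normal subgroup $F_0$ of $F$ is nonamenable, and it acts freely on $(\overline\Gamma/F)\setminus\{F\}$. The centralizer in $F$ of a nontrivial element of $\overline\Gamma$ is trivial or cyclic, so such an element has an infinite $F_0$-conjugacy class. Finally, a nontrivial element of $\bigoplus_i\Sigma_i$ has a finite nonempty support, whereas all $F_0$-orbits in $I$ are infinite.
\end{proof}

\subsection{Operator-valued free Araki--Woods algebras}
We recall Shlyakhtenko's construction \cite{Sh99} in the form given in \cite[Section 5]{KW24}, with zero twist. Let $\phi$ be a weight on a von Neumann algebra $\bB$. A \emph{Tomita correspondence} is a $\bB$-bimodule $\cH$ with an antiunitary involution $J$ and a one-parameter unitary group $(U_t)$ commuting with $J$, such that
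$$J(a\xi b)=b^*(J\xi)a^*,\qquad U_t(a\xi b)=\sigma_t^\phi(a)(U_t\xi)\sigma_t^\phi(b).$$
The algebra $\Phi(\cH)$ acts on the Fock space $\cF(\cH)=\rL^2(\bB)\oplus\bigoplus_{n\geq1}\cH^{\otimes_{\bB}n}$. It is generated by $\bB$ and by field operators $s(\xi)$, which map $\rL^2(\bB)$ into $\cH$. Here $\xi$ ranges over a real space of bounded vectors determined by $J$ and $(U_t)$. We need the following facts.
\begin{itemize}
\item Compression to $\rL^2(\bB)$ is a faithful normal conditional expectation $E:\Phi(\cH)\to\bB$. The space $\cF(\cH)$ is the GNS space of $\phi\circ E$, and the modular conjugation restricts to $J$ on $\cH$.
\item Let $\eta$ be a $\phi$-preserving automorphism of $\bB$. Let $V$ be a unitary of $\cH$ which commutes with $J$ and $(U_t)$ and satisfies $V(a\xi b)=\eta(a)(V\xi)\eta(b)$. The tensor powers of $V$ give the standard implementation of an automorphism of $\Phi(\cH)$ which extends $\eta$ and preserves $\phi\circ E$. We call it the \emph{second quantization} of $(\eta,V)$. That of $(\sigma_t^\phi,U_t)$ is $\sigma_t^{\phi\circ E}$.
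\item $\Phi(\cH\oplus\cH)=\Phi(\cH)*_{\bB}\Phi(\cH)$.
\end{itemize}

\subsection{Construction of the factor}
Put $C=B\ovt B^{\op}$, and write $\overline w=(w^*)^{\op}$ for $w\in B$. The automorphisms $\alpha_g\otimes\alpha_g^{\op}$ and the unitaries $u(g,h)\otimes\overline{u(g,h)}$ form a cocycle action on $C$. Let $\cC=C\rtimes G$, with canonical unitaries $V_g$. By \eqref{def B}, Lemma \ref{outer} applies to $C\subset\cC$. Since $\epsilon_B\circ\alpha$ is injective, the formula
$$V(\Ad(w)\alpha_g)=(w\otimes\overline w)V_g$$
defines a morphism $V$ from the group $\Inn(B)\alpha(G)$ to $\cU(\cC)$. This group contains $\sigma_t^\varphi$, and we put $U_t=V(\sigma_t^\varphi)$. This one-parameter group is Borel, hence continuous. It commutes with every $V_g$, because $\alpha_g$ commutes with $\sigma^\varphi$.

Let $\nu$ be the Riesz product $\prod_{k\geq1}(1+\cos(4^kx))\,\frac{dx}{2\pi}$, and let $w_\nu$ be the operator of multiplication by $e^{\ri x}$ on $\rL^2(\nu)$. For each $m\in\Z$ we have $\hat\nu(4^k+m)=\frac12\hat\nu(m)$ when $k$ is large. So $w_\nu^{4^k}\to\frac12$ weakly.

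Let $\cC$ act on $H=\rL^2(\cC)\otimes\rL^2(\nu)$. Through $C$, this makes $H$ a $B$-bimodule. The commutant $\cC'$ is properly infinite, so it is generated by two unitaries \cite{Wo69}. Send the five generators of $\F_5$ to these two unitaries, to $1\otimes w_\nu$, to $\ri$ and to $1$. We obtain a representation $\rho$ of $\Lambda$ on $H$ with
$$\rho(\Lambda)'=\cC,$$
and Lemma \ref{subgroup} applies to $\Lambda_0=\ker\rho$.

Let $\bB=B\oplus B$, with weight $\phi=\varphi\oplus\varphi$ and minimal central projections $p_1,p_2$. Let $\bH=H\oplus\overline H$. We view it as a $\bB$-bimodule with $H=p_1\bH p_2$ and with the conjugate bimodule $\overline H=p_2\bH p_1$. (Two corners are needed to make the scalar automorphisms of $H$ inner.) Together with $J(\xi,\overline\eta)=(\eta,\overline\xi)$ and $U_t\oplus\overline U_t$, it is a Tomita correspondence. The representation $\rho\oplus\overline\rho$ commutes with all this structure. Let
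$$\cH=\operatorname{Ind}_\Lambda^\Gamma(\bH)=\ell^2(\Gamma/\Lambda)\otimes\bH,$$
and identify $\bH$ with the summand of the trivial coset. The group $\Gamma$ acts on $\Phi(\cH)$ by second quantization, and it fixes $\bB$ pointwise. We define
$$M=\Phi(\cH)\rtimes\Gamma\ \supset\ D=\bB\ovt P.$$
We still write $E:M\to\bB$ for the expectation, and we put $\phi_M=\phi\circ E$. We have $\rL^2(M)=\cF(\cH)\otimes\ell^2(\Gamma)$, and we identify $\cF(\cH)$ with $\cF(\cH)\otimes\delta_1$. Let $\Pi$ be the representation $\Pi(\gamma)\xi=u_\gamma\xi u_\gamma^*$ of $\Gamma$ on $\rL^2(M)$. We also fix a faithful normal state on $\bB$. Its vector $\Omega\in\rL^2(\bB)$ is $P$-central, and it is cyclic and separating for $M$.

For von Neumann subalgebras $X,Y\subset M$, let
$$I(X,Y)=\{v\in M\mid Xv\subset y_1Y+\dots+y_rY\text{ for some }y_1,\dots,y_r\in M\}.$$
Clearly $I(X,Y)I(Y,Z)\subset I(X,Z)$.

\begin{lemma}\label{structure}
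\begin{enumerate}
\item The space of $\Pi(\Gamma)$-invariant vectors is $\rL^2(\bB)$. We have $P'\cap M=\bB$, and $M$ is a factor.
\item The projection of $\rL^2(M)$ onto $H$ belongs to $\Pi(\Gamma)''$.
\item $I(P,P)$ is a weakly dense subalgebra of $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
The space $\rL^2(M)$ is an orthogonal sum indexed by $\bigsqcup_{n\geq0}(\Gamma/\Lambda)^n\times\Gamma$. The representation $\Pi$ permutes the summands, by translation on $\Gamma/\Lambda$ and by conjugation on $\Gamma$. Invariant vectors are supported on finite orbits.

(1) The only finite $\Gamma$-orbit corresponds to $\rL^2(\bB)$. If $x\in P'\cap M$, then $x\Omega\in\rL^2(\bB)$, so $x\in\bB$. The center of $M$ is therefore contained in $\C p_1+\C p_2$. It does not contain $p_1$, because $p_1\rL^2(M)p_2\neq0$.

(2) By Lemma \ref{subgroup}, the space of $\Pi(\Lambda_0)$-invariant vectors is $\cF(\bH)$. Its projection $e_0$ lies in $\Pi(\Gamma)''$. We separate $H$ from the rest by a weak limit, as in \cite[Section 3]{Va24}. Take $\gamma_k\in\Lambda$ with $\rho(\gamma_k)=\ri\otimes w_\nu^{4^k}$. On a relative tensor product of $a$ copies of $H$ and $b$ copies of $\overline H$, the unitary $\Pi(\gamma_k)$ acts only on the multiplicity space. It converges weakly there to $(\ri/2)^a(-\ri/2)^b$. So $H$ is the $\ri/2$-eigenspace of $\lim_k\Pi(\gamma_k)e_0\in\Pi(\Gamma)''$.

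(3) The algebra $I(P,P)$ contains $P$ and $\bB$. We must show that it is contained in $D$. Write $\rL^2(M)\ominus\rL^2(D)=\cF^\circ\otimes\ell^2(\Gamma)$, where $\cF^\circ=\cF(\cH)\ominus\rL^2(\bB)$. A $P$-subbimodule of finite right dimension in this space is given by a projection $f\in\cB(\cF^\circ)\ovt P$ of finite trace which commutes with the left action of $\Gamma$. For $x\in(\Gamma/\Lambda)^n$ with $n\geq1$, let $q_x$ be the projection onto the corresponding summand of $\cF^\circ$. The function $x\mapsto(\Tr\otimes\tau)(fq_x)$ is summable and $\Gamma$-invariant, and all orbits are infinite. So $f=0$. Now if $v\in I(P,P)$, the bimodule generated by $v\Omega$ has finite right dimension. It is therefore contained in $\rL^2(D)$, and $v\in D$.
\end{proof}

The pair formed by $\alpha_g\oplus\alpha_g$ and $1\otimes(V_g\oplus\overline V_g)$ has a second quantization, which commutes with the action of $\Gamma$. Let $\hat\alpha_g$ be its extension to $M$ that fixes $P$ pointwise. It is Borel in $g$ and it preserves $\phi_M$.

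If a unitary $w$ lies in the centralizer of $\varphi$, the same procedure applied to $\Ad(w)$ and $V(\Ad w)$ gives $\Ad(w\oplus w)$. Applied to $\sigma_t^\varphi$ and $U_t$, it gives $\sigma_t^{\phi_M}$. Since $\alpha$ preserves $\varphi$, the unitaries $u(g,h)$ lie in the centralizer of $\varphi$, and so do the unitaries implementing $\alpha_{z_t}\sigma^\varphi_{-t}$. As $V$ is a morphism, we conclude that $(\hat\alpha,u\oplus u)$ is an $\omega$-action, and that $\kappa=\epsilon_M\circ\hat\alpha$ satisfies $\kappa\circ\iota=\sigma^M$.

If $\hat\alpha_g=\Ad(w)$, then $w\in P'\cap M=\bB$, so $\alpha_g$ is inner and $g=1$. Thus $\kappa$ is injective. If $\iota$ is trivial, then $\varphi$ is a trace and $U_t=1$. In this case $\phi_M$ is a trace, and $M$ is of type $\II_\infty$ because it contains the $\II_\infty$ algebra $\bB$ with expectation. It remains to prove that $\kappa$ is surjective.

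\subsection{Every automorphism fixes $P$ up to unitary conjugacy}
Fix $\Theta\in\Aut(M)$ and put $Q=\Theta(P)$. We use the following standard fact.

\begin{lemma}\label{fusion}
Let $\cK_1$ be a $Q$-$P$-bimodule and $\cK_2$ a $P$-$Q$-bimodule. If $\cK_1\otimes_P\cK_2$ has a nonzero $Q$-central vector, then $\cK_1$ and $\overline{\cK_2}$ have a common nonzero subbimodule of finite right dimension.
\end{lemma}
\begin{proof}
The commutant of the right action of $P$ on $\cK_1\oplus\overline{\cK_2}$ is semifinite, and $\cK_1\otimes_P\cK_2$ is an off-diagonal corner of its $\rL^2$-space. Take the polar decomposition of the central vector, and cut it by a nonzero spectral projection of finite trace.
\end{proof}

The next proof follows Popa's malleability argument \cite{Po06,IPP08}.

\begin{lemma}\label{deformation}
For $i=1,2$, the space $\Theta(p_i)\rL^2(M)$ contains a nonzero $Q$-$P$-subbimodule of finite right dimension.
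\end{lemma}
\begin{proof}
Put $q=\Theta(p_i)$. We claim that there is a $D$-$Q$-bimodule $\cK$ such that $q\rL^2(M)\otimes_D\cK$ has a nonzero $Q$-central vector. Suppose not.

Let $\widetilde M=\Phi(\cH\oplus\cH)\rtimes\Gamma=M*_DM$, and identify $M$ with the first copy. By second quantization, the rotations of $\cH\oplus\cH$ give a flow $(\delta_t)$ on $\widetilde M$, and $1\oplus(-1)$ gives an automorphism $\varsigma$. Then $\delta_{\pi/2}(M)$ is the second copy of $M$, $\varsigma|_M=\id$ and $\varsigma\delta_t=\delta_{-t}\varsigma$. Sorting reduced words by their first letter, we see that the two bimodules
$${}_M\bigl(\rL^2(\widetilde M)\ominus\rL^2(M)\bigr)_M\qquad\text{and}\qquad{}_M\rL^2(\widetilde M)_{\delta_{\pi/2}(M)}$$
are of the form $\rL^2(M)\otimes_D\cK$.

Let $\xi_0\in\rL^2(M)$ be the image of $\Omega$ under the standard implementation of $\Theta$. It is $Q$-central, and it is separating for $\widetilde M$. If $y\in Q'\cap q\widetilde M$, then $(y-E_M(y))\xi_0$ is a $Q$-central vector of $q(\rL^2(\widetilde M)\ominus\rL^2(M))$, so it is zero. Hence
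\begin{equation}\label{commutant}
Q'\cap q\widetilde M\subset M.
\end{equation}

Let $\Gamma$ act on $q\rL^2(\widetilde M)\delta_t(q)$ by $\xi\mapsto\Theta(u_\gamma)\,\xi\,\delta_t(\Theta(u_\gamma))^*$. As $t\to0$, the vectors $q\xi_0\delta_t(q)$ are almost invariant and converge to $q\xi_0q\neq0$. By property (T), there is a nonzero invariant vector for $t=\pi/2^n$ with $n$ large. Its polar decomposition gives a nonzero partial isometry $v\in q\widetilde M\delta_t(q)$ such that $xv=v\delta_t(x)$ for all $x\in Q$.

By \eqref{commutant}, $vv^*\in M$, so $\varsigma(vv^*)=vv^*$. It follows that $v'=\delta_t(\varsigma(v)^*v)$ is a nonzero partial isometry in $q\widetilde M\delta_{2t}(q)$, with $xv'=v'\delta_{2t}(x)$ for all $x\in Q$. Iterating, we may assume that $t=\pi/2$. Then $v\,\delta_{\pi/2}(\xi_0)$ is a nonzero $Q$-central vector in the $q$-corner of the second bimodule above. This contradiction proves the claim.

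Since $\bB$ is amenable, $\rL^2(\bB)$ is weakly contained in the coarse $\bB$-bimodule \cite{Co76}. So the $D$-bimodule $\rL^2(D)$ is weakly contained in $\rL^2(D)\otimes_P\rL^2(D)$. Weak containment passes to relative tensor products \cite[Lemma 1.7]{AD95}. Hence $q\rL^2(M)\otimes_D\cK$ is weakly contained in $q\rL^2(M)\otimes_P\cK$. By property (T), the latter also has a nonzero $Q$-central vector, and we conclude with Lemma \ref{fusion}.
\end{proof}

\begin{proposition}\label{conjugacy}
There is a unitary $v\in M$ such that $\Theta(x)=vxv^*$ for all $x\in P$.
\end{proposition}
\begin{proof}
Fix $i$ and put $q=\Theta(p_i)$. Let $\cL\subset q\rL^2(M)$ be given by Lemma \ref{deformation}. We can write $\cL\cong p\rL^2(P)^{n}$, where $Q$ acts through a unital normal morphism $\pi:Q\to pM_n(P)p$. The inclusion of $\cL$ in $\rL^2(M)$ is given by a row of vectors. Its polar decomposition yields a nonzero partial isometry $v=(v_k)\in M_{1,n}(qM)$ such that
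$$v=vp,\qquad xv=v\pi(x)\quad\text{for all }x\in Q.$$
In particular $v_k\in I(Q,P)$.

\emph{Step 1: we may assume that $\pi(Q)\subset pM_n(P)p$ is irreducible and of finite index.} Choose $k$ and $j$ with $v_kp_j\neq0$. Lemma \ref{deformation}, applied to $\Theta^{-1}$, gives a $P$-$Q$-bimodule $\cL'\subset p_j\rL^2(M)$ of finite right dimension. As above, it comes with a morphism $\pi':P\to M_m(Q)$ and a nonzero partial isometry $w=(w_l)\in M_{1,m}(p_jM)$ such that $yw=w\pi'(y)$ for all $y\in P$. The projection $ww^*$ lies in the factor $P'\cap p_jMp_j=\bB p_j$. So after multiplying $w$ on the left by a unitary of $\bB$, we may assume that $v_kw\neq0$.

The row $r=(v_kw_l)_{k,l}$ is then nonzero, and it satisfies $xr=r\pi''(x)$ for all $x\in Q$, where $\pi''=(\id\otimes\pi')\circ\pi$. By Lemma \ref{structure}, its entries lie in $I(Q,Q)\subset\Theta(D)=\Theta(\bB)\ovt Q$. Applying a suitable normal functional of $\Theta(\bB)$, we get a nonzero row with entries in $Q$ which satisfies the same relation. Its adjoint is a central vector in the bimodule of $\pi''$, which is $\cL\otimes_P\cL'$. By Lemma \ref{fusion}, $\cL$ and $\overline{\cL'}$ have a common nonzero subbimodule. It has finite dimension on both sides, so it contains an irreducible subbimodule. We replace $\cL$ by the latter, and we choose $\pi$ and $v$ accordingly.

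\emph{Step 2: $\pi$ is onto.} By finite index, $M_n(P)p$ is finitely generated as a right $\pi(Q)$-module. Since $\pi(x)v^*=v^*x$, this gives $v_k^*\in I(P,Q)$ for all $k$. By Lemma \ref{structure}(3) and weak density,
$$v^*\Theta(D)v\subset M_n(D)\qquad\text{and}\qquad vM_n(D)v^*\subset\Theta(D).$$
The projection $e=vv^*$ lies in $Q'\cap M=\Theta(\bB)$. The projection $v^*v\leq p$ lies in $\bB\ovt M_n(P)$ and commutes with $\pi(Q)$. By irreducibility, it equals $f\otimes p$ for some projection $f\in\bB$. Therefore $\Ad(v^*)$ is an isomorphism
$$e\Theta(\bB)e\ovt Q\longrightarrow f\bB f\ovt pM_n(P)p.$$
It maps $eQ$ onto $f\otimes\pi(Q)$. It maps $e\Theta(\bB)e$ into the relative commutant of $f\otimes\pi(Q)$, which is $f\bB f\otimes p$. So its range is contained in $f\bB f\ovt\pi(Q)$, and $\pi(Q)=pM_n(P)p$.

\emph{Step 3: conclusion.} By Theorem \ref{CIOS}(3), we may take $n=1$, $p=1$ and $\pi\circ\Theta=\id_P$. So for each $i$ we have an index $j(i)$ and a nonzero partial isometry $v^{(i)}\in\Theta(p_i)Mp_{j(i)}$ with $\Theta(x)v^{(i)}=v^{(i)}x$ for all $x\in P$. Its two supports lie in the infinite factors $\Theta(\bB p_i)$ and $\bB p_{j(i)}$. Choose sequences $(a_k)$ and $(b_k)$ of isometries with orthogonal ranges in these two factors, and replace $v^{(i)}$ by $\sum_ka_kv^{(i)}b_k^*$. Both supports are now infinite, hence equivalent to the units. So we may assume that they are $\Theta(p_i)$ and $p_{j(i)}$.

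If $j(1)=j(2)$, then $v^{(1)}v^{(2)*}$ is a nonzero element of $\Theta(p_1)\Theta(\bB)\Theta(p_2)=0$, which is absurd. Hence $v^{(1)}+v^{(2)}$ is the required unitary.
\end{proof}

\subsection{Proof of Theorem \ref{rigid}}
Let $\Theta\in\Aut(M)$. We show that $\epsilon_M(\Theta)\in\kappa(G)$. By Proposition \ref{conjugacy}, we may assume that $\Theta$ fixes $P$ pointwise. Its standard implementation $W$ then commutes with $\Pi(\Gamma)$. By Lemma \ref{structure}, $\Theta(\bB)=\bB$, and $W$ preserves both $\rL^2(\bB)$ and $H$. In particular $\Theta$ commutes with $E$. Since $H=p_1Hp_2$, it fixes $p_1$ and $p_2$, and we can write $\Theta|_{\bB}=\Theta_1\oplus\Theta_2$.

The unitary $W|_H$ belongs to $\rho(\Lambda)'=\cC$, and it implements $\Theta_1\otimes\Theta_2^{\op}$ on $C$. By Lemma \ref{outer}, $W|_H\in\cU(C)V_g$ for some $g\in G$. Replacing $\Theta$ by $\Theta\hat\alpha_g^{-1}$, we may assume that $\Theta_1\otimes\Theta_2^{\op}$ is inner. Then $\Theta_1$ and $\Theta_2$ are inner. After a perturbation by a unitary of $\bB$, we may assume that $\Theta|_{\bB}=\id$.

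Now $W$ is the identity on $\rL^2(\bB)$, and $W|_H\in C'\cap\cC$ is a scalar $\zeta$. After composing $\Theta$ with $\Ad(\overline\zeta p_1+p_2)$, we have $W|_H=1$. Since $W$ commutes with the modular conjugation and with $\Pi(\Gamma)$, it is the identity on $\cH$. For every field operator $s(\xi)$ it follows that
$$\Theta(s(\xi))\Omega=Ws(\xi)W^*\Omega=s(\xi)\Omega.$$
So $\Theta$ fixes $\bB$, $P$ and all the field operators, and $\Theta=\id$. \qed

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main classification}]
Each of (3) and (4) implies (2), and $(2)\Rightarrow(1)$ is Proposition \ref{necessity}. Assume (1). The factor $B$ of \eqref{def B} gives (3). Theorem \ref{rigid} and Lemma \ref{bijective} give (4).

Suppose that $\iota$ is trivial. Then Theorem \ref{main hyperfinite} gives (3) in type $\II_1$. The factor of Theorem \ref{rigid} is of type $\II_\infty$, and all its automorphisms preserve the trace. By Remark \ref{corner}, its $\II_1$ corners carry a bijective kernel with obstruction $\theta$, and Lemma \ref{bijective} applies again.

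Suppose that $\iota$ is injective. A factor as in (4) is full and has injective outer modular flow. It is of type $\III_1$, since type $\III_0$ factors are never full \cite{Co74}. Lemma \ref{outer}, applied to the flow $\sigma^\varphi$, shows that the core of $B$ is a factor, so $B$ is also of type $\III_1$. Its core is therefore $R\ovt\cB(\ell^2)$. The canonical extension of $\alpha$ to the core is a trace preserving $\omega$-action which is inner along $\iota$. By Remark \ref{corner}, we get a kernel on $R$ with obstruction $\theta$ which is trivial on $\iota(\R)$. Conversely, such a kernel satisfies (2).
\end{proof}

\begin{proposition}\label{restriction}
Let $G$ be compact and $K=\overline{\iota(\R)}$. Then $\theta$ is isotropic along $\iota$ if and only if $\theta|_K$ is.
\end{proposition}
\begin{proof}
It suffices to show that for a compact group, (I1) and (I2) have exactly one Borel solution $\lambda$. Indeed, the solution for $G$ then restricts to the solution for $K$, and (I3) only involves this restriction. The quotient of two solutions is a Borel bicharacter of $G\times\R$, which is trivial because $G$ is compact. This proves uniqueness.

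For existence, consider the crossed product $B_0$ from the proof of Proposition \ref{sufficiency}, whose definition does not involve $\lambda$. By irreducibility and \eqref{v1}, the extensions of $\alpha_g\otimes\id$ to $B_0$ correspond to the Borel solutions $\lambda(g,\cdot)$ of (I1). Associativity in \eqref{v1} shows that $(s,t)\mapsto\omega^g(z_s,z_t)$ is a $2$-cocycle of $\R$. Since $H^2(\R,\T)=0$, extensions exist. They form a coset of the $\sigma$-compact group $\hat\gamma(\R)$, and they commute with $\hat\gamma$. By the Arsenin--Kunugui theorem \cite[Theorem 18.18]{Ke95}, there is a Borel choice $g\mapsto\tilde\alpha_g$ of extensions. Then
$$\tilde\alpha_g\tilde\alpha_h=\Ad(u(g,h))\,\tilde\alpha_{gh}\,\hat\gamma_{c(g,h)}$$
for a Borel map $c:G^2\to\R$, which is a cocycle by associativity. Since $H^2(G,\R)=0$, we can modify the $\tilde\alpha_g$ by dual automorphisms so that $c=0$. Then (I2) holds by \eqref{v2}.
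\end{proof}

\begin{proof}[Proof of Corollary \ref{main compact}]
(1) The group $K$ is compact, connected and abelian. By \cite[Theorem E]{Ma25}, the triple $(K,\iota,\theta|_K)$ satisfies condition (2) of Theorem \ref{main classification} if and only if $\cq(\xi)=0$. We conclude with Proposition \ref{restriction} and Theorem \ref{main classification}.

(2) If $\log(S)$ is quadratically free, no such factor exists by \cite[Theorem B]{Ma25}. Otherwise there is a nonzero integral quadratic form $\cq$ for $\widehat S$ with $\cq(\xi)=0$ \cite[Section 5]{Ma25}. By (1), there is a full factor $M$ with triple $(\widehat S,\iota_S,\cq)$. Since $\cq\neq0$, it has no almost periodic state, again by \cite[Section 5]{Ma25}.
\end{proof}

\begin{remark}\label{remark R3}
Proposition \ref{restriction} fails for noncompact groups. Take $G=\R^3$ and $\omega(g,h,k)=e^{\ri g_1h_2k_3}$. The restriction of $[\omega]$ to any line is trivial. However,
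$$\omega_z(g,h)/\omega_z(h,g)=e^{\ri\det(z,g,h)},$$
while (I2) forces $\omega_{z_t}$ to be symmetric. So $[\omega]$ is isotropic only along the trivial subgroup. The pair $(\R^3,[\omega])$ is thus equal to $(\Out(M),\Ob(M))$ for some full $\II_1$ factor, but for no type $\III$ factor.
\end{remark}

\end{document}
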